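\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}

\title[Mordell--Weil ranks of elliptic threefolds]{Mordell--Weil ranks of elliptic threefolds\\ over the projective plane}
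\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Weierstrass model with canonical singularities over the complex projective plane has Mordell--Weil rank at most $141$, whatever its degree, and that an elliptic Calabi--Yau threefold has Mordell--Weil rank at most $17$. The proof weighs the singular points of the discriminant against the middle cohomology of the threefold, using a pencil of lines, blow-ups, and local heights.
\end{abstract}

\maketitle

\section{Introduction}

A long-standing question about elliptic curves over complex function fields asks whether their ranks are bounded. Over $\C(t)$, Shioda found a curve of rank $68$~\cite{Shioda}, while the general upper bound, which comes from the Shioda--Tate formula, grows linearly with the degree of the equation.

Here we look at the same question in two or more variables. A \emph{Weierstrass model of degree $k\ge1$} over $\PP^m$ is an elliptic fibration
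\[
W:\quad y^2=x^3+fx+g,
\]
where $f$ and $g$ are forms of degrees $4k$ and $6k$ with $4f^3+27g^2\neq0$. It is \emph{minimal} if there is no hypersurface along which $f$ and $g$ vanish to orders at least $4$ and $6$. The group $\MW(W)$ of rational sections is then finitely generated, and restriction to a general line shows that its rank is at most $10k-2$.

Every curve over $\C(t)$ reappears as a cone over a point of $\PP^2$, so the problem only becomes different from the one-variable problem if the singularities are restricted. The natural restriction is that $W$ have \emph{canonical} singularities. This allows all Kodaira fibres and puts no condition on the $j$--invariant. It holds, for instance, if there is no point at which $f$ and $g$ vanish to orders at least $4$ and $6$. Our main result is that, in this class, the rank does not grow with the degree.

\begin{thm}\label{t:main}
Let $W$ be a Weierstrass model of any degree $k\ge1$ over $\PP^m$, with $m\ge2$. If $W$ has canonical singularities, then $\rk\MW(W)\le141$.
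\end{thm}

To the best of our knowledge, all earlier bounds are linear in $k$. Hulek and Kloosterman~\cite{HK} expressed the rank in terms of the cohomology of $W$. When $f=0$, Cogolludo-Agust\'in and Libgober~\cite{CL} related it to the topology of the curve $\{g=0\}$, and Kloosterman~\cite{Kloosterman} obtained a bound of about $5.34k$ if this curve has only nodes and cusps.

The case that has received most attention is that of Calabi--Yau threefolds, where the rank counts the abelian gauge fields of an F-theory compactification. Grassi, Miranda, Paranjape, Srinivas, and Weigand~\cite[Theorem~6.1]{GMPSW} recently proved that the rank is at most $28$ if the base is $\PP^2$, and at most $18$ otherwise. Earlier, Lee and Weigand~\cite{LW} had argued on physical grounds for the bound $16$ over bases other than $\PP^2$. The largest value that we know to occur is $12$, due to Burek~\cite{Burek}. We denote the Hirzebruch surfaces by $\F_e$.

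\begin{thm}\label{t:CY}
An elliptic Calabi--Yau threefold with a rational section has Mordell--Weil rank at most $17$. If the fibration is birational to an anticanonical Weierstrass model over $\PP^2$, or over $\F_e$ with $e\neq0,2$, then the rank is at most $16$.
\end{thm}

Both theorems come from an inequality that needs no assumption on the singularities. The \emph{conductor degree} of $W$ is the degree of the reduced discriminant, with the components of additive reduction counted twice.

\begin{thm}\label{t:inequality}
Let $W$ be a minimal Weierstrass model over $\PP^2$, of rank $r$ and conductor degree $n$. Let $X$ be a resolution of $W$, and $p_g=h^{3,0}(X)$. Then
\[
(r+2)(n+2+2p_g)\le n^2.
\]
If $h^{2,0}(X)=0$, then moreover
\begin{equation}\label{e:main}
(n-r-2)(n-2r-4)\ge 2(p_g-1)(r+2).
\end{equation}
\end{thm}

The proof has two halves, Theorems~\ref{t:sections} and~\ref{t:obstruction} below. Both concern the number $\Gamma$ of vanishing cycles in a general pencil of lines. Singular points of the discriminant make $\Gamma$ smaller. The first half says that a large rank needs so many singular points that $\Gamma<n^2/(r+2)$. The second half says that $\Gamma$ cannot be too small.

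The second half resembles an argument of Golla and K\"utle~\cite[Sections~4.1 and~4.2]{GK}. They rule out configurations of singular points on a plane curve by observing that each point uses up part of the middle cohomology of a cyclic branched cover of the plane, and that the positive definite part of this cohomology is never available. They also count the ramification of a pencil of lines. Here the analogue of the branched cover is the elliptic fibration, and the unavailable part is $H^{3,0}\oplus H^{0,3}$.

The first half rests on three intersection-theoretic relations, one of which is quartic in the sections. For Calabi--Yau threefolds with nodes, such relations are the anomaly equations of six-dimensional supergravity. Park and Taylor~\cite{PT} combined these with the Cauchy--Schwarz inequality to obtain the bound $17$ for theories with abelian gauge group and no tensor multiplets, and theirs is the closest precedent that we know. What is added here is a version for all degrees and all singularities. Averaging quadratic and quartic identities over a sphere is familiar from Venkov's work on lattices~\cite{Venkov}. The behaviour of heights under blow-ups is the height jump studied in~\cite{BHdJ}, and the infinite sequence of blow-ups in Lemma~\ref{l:square} is modelled on~\cite{BKK}. Xie, Yu, and Zheng~\cite{XYZ} use similar positive classes on cyclic covers branched along line arrangements.

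\begin{rmk}
We have no reason to think that $141$ is optimal, and we do not know whether rank $17$ occurs over $\F_0$ or $\F_2$. Our results do not bound ranks over $\C(t)$: cones have $p_g=0$.
\end{rmk}

\subsection*{Organisation} Section~\ref{s:background} fixes the notation and collects what we need about heights. Sections~\ref{s:sections} and~\ref{s:obstruction} contain the two halves of the argument, and the latter ends with the proofs of Theorems~\ref{t:main} and~\ref{t:inequality}. Section~\ref{s:CY} deals with Calabi--Yau threefolds.

\section{Background, notation and conventions}\label{s:background}

Until the end of Section~\ref{s:obstruction}, $W$ is a minimal Weierstrass model of degree $k\ge1$ over $\PP^2$, with zero section $O$ and rank $r$. We write $\MW_\Q$ and $\MW_\R$ for $\MW(W)\otimes\Q$ and $\MW(W)\otimes\R$. The reduced discriminant curve is $\Delta$, and $U=\PP^2\setminus\Delta$. Each component of $\Delta$ is \emph{multiplicative} (of type $I_m$, $m\ge1$) or \emph{additive}. Its \emph{exponent} is $1$ in the first case and $2$ in the second. The conductor degree $n$ is the sum of the degrees of the components weighted by their exponents, so $n\le12k$. We refer to~\cite{SS} for elliptic surfaces.

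\subsection{Periods and logarithms}

The period lattices of the fibres form a local system on $U$, and we let $\V$ be the associated rational local system of rank $2$. The exponent of a component of $\Delta$ is the codimension of the subspace fixed by its meridian. Let $j$ denote the inclusion of the complement of $\Delta$. On a disc $\D$ meeting $\Delta$ transversely, at points whose exponents add up to $n_\D$, we have
\begin{equation}\label{e:disc}
\dim H^1(\D,j_*\V)=n_\D-2+\dim H^0(\D,j_*\V).
\end{equation}
On a general line $\ell$, the only cohomology of $j_*\V$ is $H^1$, which has dimension $n-4$.

Let $\Ic$ be the intersection complex of $\V$ on $\PP^2$~\cite{BBD}, normalised so that $\Ic|_U=\V$. It agrees with $j_*\V$ away from the singular points of $\Delta$, and its stalks have cohomology in degrees $0$ and $1$ only. For an open set $\Nc$, the group $H^1(\Nc,\Ic)$ consists of the classes in $H^1(\Nc\setminus\Delta,\V)$ that vanish on all meridians. We set $b_i=\dim H^i(\PP^2,\Ic)$. Then $b_0=b_4=0$ and $b_1=b_3$ by duality. Since $\pi_1(\ell\setminus\Delta)\to\pi_1(U)$ is onto, $b_1\le n-4$.

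By a \emph{model} we mean a smooth projective surface $Z$ with a generically finite morphism to $\PP^2$. Near each point of $Z$, the pulled-back fibration has a Weierstrass equation that is minimal along every curve. Its fibrewise smooth locus is a family of groups $G$, and $\exp\colon\operatorname{Lie}G\to G$ is a surjective local biholomorphism. Kodaira's theory gives two facts near a general point of any curve $C\subset Z$:
\begin{enumerate}
\item[(K1)] every $s\in\MW(W)$ has a non-zero multiple that is a holomorphic section of $G$;
\item[(K2)] every period fixed by the meridian of $C$ extends holomorphically across $C$.
\end{enumerate}

The obstruction to writing a section $s$ as the exponential of a single-valued section of $\operatorname{Lie}G$ gives a class $[s]\in H^1(U,\V)$. By (K1), it lies in $H^1(\PP^2,\Ic)$.

\begin{lemma}\label{l:log}
Let $\Nc$ be a small ball in a model, and $D$ a curve containing the preimage of $\Delta$. If $[s]$ vanishes in $H^1(\Nc\setminus D,\V)$, then a non-zero multiple of $s$ has the form $\exp(w)$ with $w$ holomorphic on $\Nc$. In particular, this multiple is a holomorphic section of $G$ over $\Nc$.
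\end{lemma}

\begin{proof}
After passing to a multiple, $s=\exp(w)$ on $\Nc\setminus D$, and by (K1) $s$ has a holomorphic logarithm $w_0$ near a general point of each component of $D$. The difference $w-w_0$ is an invariant period, so $w$ extends there by (K2). By Hartogs' theorem it extends to $\Nc$.
\end{proof}

On $\PP^2$ the bundle $\operatorname{Lie}G$ is $\Oc(-k)$, which has no sections. Thus the same argument shows that $\MW_\Q\to H^1(\PP^2,\Ic)$ is injective, and $r\le b_1\le n-4$.

\subsection{Height classes}

For an irreducible curve $C$ in a model $Z$, let $\lambda_C$ be the N\'eron local height attached to the valuation $\operatorname{ord}_C$, normalised as in~\cite[Chapter~VI]{Silverman}. It does not depend on the Weierstrass equation, and it is compatible with finite extensions of the function field. For $s\neq O$ we set
\[
\Hc_Z(s)=2\sum_C\lambda_C(s)\,C,
\]
and we let $\eta_Z(s)\in\NS(Z)_\Q$ be the class of this divisor, with $\eta_Z(O)=0$. We use three standard properties of local heights, from the same chapter.

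\begin{enumerate}
\item[(H1)] The parallelogram law and the formula $\lambda_C(ms)=m^2\lambda_C(s)$ hold up to rational multiples of $\operatorname{ord}_C$ of functions that do not depend on $C$. Hence $\eta_Z$ extends to a quadratic form on $\MW_\R$ with values in $\NS(Z)_\R$.
\item[(H2)] Consider a local Weierstrass equation with holomorphic coefficients and discriminant $\delta$, not necessarily minimal. If $s$ is a holomorphic section of its fibrewise smooth locus, then $\Hc_Z(s)=2s^*O+\frac16\dv\delta$.
\item[(H3)] On a Tate curve $\C^*/q^\Z$, let $s$ be given by $z$, and let $\nu=\operatorname{ord}_Cq>0$ and $u=\operatorname{ord}_Cz$. Then
\[
2\lambda_C(s)=\frac{u^2}{\nu}+\frac16\operatorname{ord}_C\Theta,
\]
where $\Theta=q\,\vartheta(z)^{12}z^{-6}$ and $\vartheta(z)=(1-z)\prod_{i\ge1}(1-q^iz)(1-q^iz^{-1})$. The function $\Theta$ is unchanged by $z\mapsto z^{-1}$.
\end{enumerate}

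The degree $h(s)$ of $\Hc_{\PP^2}(s)$ is the canonical height of the restriction of $s$ to a general line. It is a positive definite quadratic form on $\MW_\R$.

\begin{lemma}\label{l:nef}
The class $\eta_Z(s)$ is nef for every $s\in\MW_\R$.
\end{lemma}

\begin{proof}
By continuity, we may take $s\in\MW(W)$ of infinite order. For a fixed curve $C$, the numbers $\lambda_C(ms)$, $m\ge1$, are bounded. Indeed, $\lambda_C$ is bounded outside the formal group, and in residue characteristic $0$ multiplication by an integer preserves the valuation on the formal group. Also, $\lambda_{C'}\ge0$ for all but finitely many curves $C'$. It follows that $m^2\,\eta_Z(s)\cdot C=\Hc_Z(ms)\cdot C$ is bounded below as $m\to\infty$.
\end{proof}

Let $Z'\to Z$ be the blow-up of a point $P$, with exceptional curve $E_P$. We omit pull-backs from the notation. Since $\Hc_{Z'}$ pushes forward to $\Hc_Z$,
\[
\eta_{Z'}=\eta_Z-a_PE_P,
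\]
where $a_P=\eta_{Z'}\cdot E_P$ is a positive semidefinite quadratic form on $\MW_\R$. By (H2) and Lemma~\ref{l:log},
\begin{equation}\label{e:kernel}
a_P(s)=0\quad\text{whenever $[s]$ vanishes in $H^1(\Nc\setminus D,\V)$,}
\end{equation}
for $\Nc$ a small ball around $P$ and $D$ as in the lemma.

\subsection{Multiplicative points}

We call a point $Q$ of a model \emph{multiplicative} if the local monodromy group of $\V$ at $Q$ is non-trivial and fixes a non-zero vector. Normalise the periods so that a primitive invariant period equals $1$, and exponentiate the other one. This gives a bounded holomorphic function $q$, which extends over $Q$ and vanishes there. By (K2), the fibration near $Q$ is the Tate curve $\C^*/q^\Z$. For a branch $C$ through $Q$, we write $m_C=\operatorname{ord}_Cq$. This is the order of the pole of the $j$--invariant along $C$.

A section $s$ is given by a function $z$, defined up to powers of $q$. By (K1), near a general point of a component of $\{q=0\}$, some power of $z$ is a unit times a power of $q$. Hence $z$ is single-valued, and meromorphic near $Q$, with divisor supported on $\{q=0\}$. For each branch $C$ of $\{q=0\}$ we put
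\[
\theta_C=(\operatorname{ord}_Cz)/m_C.
\]
The differences $\theta_C-\theta_{C'}$ are well-defined linear forms on $\MW_\R$. By (H2) and (H3), near $Q$ and on every blow-up of a neighbourhood of $Q$,
\begin{equation}\label{e:tate}
\Hc(s)=\sum_Cm_C\theta_C^2\,C+\tfrac16\dv\Theta.
\end{equation}
If all branches of $\{q=0\}$ at $Q$ are smooth, we define the quartic form
\[
F_Q=\frac13\sum_{\{C,C'\}}m_Cm_{C'}\,(C\cdot C')_Q\,(\theta_C-\theta_{C'})^4,
\]
where the sum is over unordered pairs of distinct branches.

\begin{lemma}\label{l:square}
For any finite set of such points $Q\in Z$, we have $\eta_Z^2\ge\sum_QF_Q$ on $\MW_\R$.
\end{lemma}

\begin{proof}
Blow up $Q$. The exceptional curve has $m_E=\nu:=\sum m_C$ and $\theta_E=\bar\theta:=\nu^{-1}\sum m_C\theta_C$, and all its points are multiplicative. Set $c_l=\sum m_C(\theta_C-\bar\theta)^l$, so that $c_1=0$. By~\eqref{e:tate},
\[
a_Q=\sum m_C\theta_C^2-\nu\bar\theta^2=c_2.
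\]
The blow-up lowers each number $C\cdot C'$ by one, and each branch meets $E$ once. Since $\sum_{\{C,C'\}}m_Cm_{C'}(\theta_C-\theta_{C'})^4=\nu c_4+3c_2^2$, we obtain
\[
F_Q-\sum_{Q'\in E}F_{Q'}=\tfrac13(\nu c_4+3c_2^2)-\tfrac13\nu c_4=a_Q^2.
\]
So $\eta^2-\sum F$ is unchanged by the blow-up. As $\eta^2\ge0$ on every model, it suffices to show that blow-ups can make $\sum F$ arbitrarily small.

We may first arrange that $\{q=0\}$ has normal crossings. At a node whose branches have multiplicities $a$ and $b$, we have $F=\varphi^4/(3a^3b^3)$ with $\varphi=ab(\theta_C-\theta_{C'})$. Blowing up produces nodes with multiplicities $(a,a+b)$ and $(a+b,b)$, and with the same $\varphi$. Now blow up all nodes, and repeat. The sum of the numbers $1/(ab)$ stays constant, while the least of the products $ab$ tends to infinity. Hence $\sum F\to0$.
\end{proof}

\subsection{A pencil of lines}

Fix a general point $o\in U$. The lines through $o$ are transverse to all branches of $\Delta$ at its singular points, and have at most simple tangencies with $\Delta$ elsewhere.

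For $p\in\Delta$, let $\Nc_p$ be a small ball around $p$. Let $\D_p$ be the disc cut out on $\Nc_p$ by a line of the pencil that is close to, but different from, the line through $p$. The map $\pi_1(\D_p\setminus\Delta)\to\pi_1(\Nc_p\setminus\Delta)$ is onto. We define
\[
\gamma_p=\dim H^1(\D_p,j_*\V)-\dim H^1(\Nc_p,\Ic),\qquad \Gamma=\sum_{p\in\Delta}\gamma_p.
\]
At a smooth point of $\Delta$ we have $H^1(\Nc_p,\Ic)=0$. By~\eqref{e:disc}, $\gamma_p$ is then $0$ if the line through $p$ is transverse to $\Delta$, and it is the exponent if the line is tangent. In particular, the sum is finite.

\section{Sections and singularities}\label{s:sections}

In this section we show that a large Mordell--Weil group leaves room for few vanishing cycles.

\begin{thm}\label{t:sections}
Every minimal Weierstrass model over $\PP^2$ satisfies
\[
(r+2)(n+\Gamma)\le n^2.
\]
\end{thm}

\begin{ex}
Equality can hold. Take $k=1$, and let $\Delta$ be the dual of a general quartic, with $24$ cusps and $28$ nodes. This is the discriminant of a double Veronese cone with $28$ nodes~\cite{ACPS}, and $r=7$. Only the four tangent lines through $o$ contribute to $\Gamma$, and the inequality reads $9\cdot(12+4)\le12^2$.
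\end{ex}

\subsection{Splitting the discriminant}

Blowing up $o$ turns the pencil into a ruling $\F_1\to\PP^1$. Choose a smooth connected projective curve $B$ and a finite morphism $B\to\PP^1$, of some degree $N$, such that the model $Z_0=B\times_{\PP^1}\F_1$ has the following properties.
\begin{enumerate}
\item The preimage of $\Delta$ is a union of sections $\sigma_1,\dots,\sigma_d$ of $Z_0\to B$. We call them \emph{strands}, and we write $n_i$ for the exponent of $\sigma_i$.
\item Along a dense open subset of each multiplicative strand, the local system of invariant periods is trivial.
\end{enumerate}
A finite extension of $\C(\PP^1)$ achieves both, since the local systems in~(2) have monodromy $\pm1$.

Let $H$ be the pull-back of the class of a line. Then $H^2=N$, and each strand is numerically equivalent to $H$. Since $a_o=0$ by~\eqref{e:kernel}, we have $\eta_{Z_0}=hH$.

We will only blow up points of the strands. Let $P$ be a point of a strand, at any stage of this process. Strands have intersection number $1$ with the fibres of the ruling. So $P$ lies on a single component of a fibre, which is reduced and transverse to the strands. A neighbourhood of $P$, with this component and the strands removed, fibres over a punctured disc. The fibre is a disc $\D_P$ with one puncture for each strand through $P$. We set $n_P=\sum_{\sigma_i\ni P}n_i$.

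\begin{lemma}\label{l:rank}
The point $P$ is multiplicative if and only if $H^0(\D_P,j_*\V)\ne0$. If it is not multiplicative, then $\dim H^1(\D_P,j_*\V)=n_P-2$, and the rank of $a_P$ is at most the rank of the restriction map $\MW_\Q\to H^1(\D_P,j_*\V)$.
\end{lemma}

\begin{proof}
If $H^0(\D_P,j_*\V)\neq0$, then it is the line of invariant periods of any strand through $P$. By~(2), the monodromy around the fibre acts trivially on this line, so $P$ is multiplicative. The converse is clear.

If $H^0(\D_P,j_*\V)=0$, the dimension is given by~\eqref{e:disc}. By the Leray spectral sequence, a class in $H^1$ of the fibred neighbourhood vanishes as soon as it vanishes on the punctured disc $\D_P$. We conclude by~\eqref{e:kernel}.
\end{proof}

Starting from $Z_0$, we repeatedly blow up the points that lie on at least two strands and are not multiplicative. This terminates, since each blow-up lowers the intersection number of two strands. Call $Z$ the resulting model. We keep the notation $\sigma_i$ for proper transforms, and use $E_P$ for the total transform of an exceptional curve. From now on, sums over $P$ run over the points that we have blown up. Then
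\begin{equation}\label{e:classes}
\eta_Z=hH-\sum_Pa_PE_P,\qquad \sigma_i\equiv H-\sum_{P\in\sigma_i}E_P.
\end{equation}
By Lemma~\ref{l:rank}, on $Z$ each additive strand is disjoint from all other strands, and each point of a multiplicative strand is multiplicative.

A \emph{crossing} $c$ consists of a point $Q$ of a multiplicative strand of $Z$, together with an unordered pair $\{C,C'\}$ of distinct branches of $\{q=0\}$ at $Q$. At least one of the two is a strand, and the other may be a component of a fibre. Let $\varepsilon_C=1/m_C$ if $C$ is a strand, and $\varepsilon_C=0$ otherwise. We set
\[
I_c=m_Cm_{C'}(C\cdot C')_Q,\qquad \varepsilon_c=\varepsilon_C+\varepsilon_{C'},\qquad v_c=\pm(\theta_C-\theta_{C'}).
\]

\subsection{Three relations}

\begin{prop}\label{p:relations}
The following relations hold on $\MW_\R$:
\begin{align}
Nh^2&\ge\sum_Pa_P^2+\frac13\sum_cI_cv_c^4,\label{e:I}\\
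Nnh&=\sum_Pn_Pa_P+\sum_cI_c\varepsilon_cv_c^2,\label{e:II}\\
Nn(n-2)&=\sum_Pn_P(n_P-2)+\sum_cI_c\varepsilon_c^2.\label{e:III}
\end{align}
\end{prop}

\begin{proof}
Relation~\eqref{e:I} is Lemma~\ref{l:square}, because $\eta_Z^2=Nh^2-\sum a_P^2$.

By~\eqref{e:classes}, $\eta_Z\cdot\sum n_i\sigma_i=Nnh-\sum n_Pa_P$. To prove~\eqref{e:II}, we compute $\eta_Z(s)\cdot\sigma$ for each strand $\sigma$. It is enough to do so for $s\in\MW(W)$ of infinite order, and we may replace $s$ with a multiple.

Suppose that $\sigma$ is additive. Near a point of $\sigma$, the complement of $\sigma$ and of the fibre has fundamental group $\Z^2$. The meridian of $\sigma$ fixes no non-zero vector, so $\V$ has no cohomology there. By Lemma~\ref{l:log} and compactness, we may assume that $s$ is a holomorphic section of $G$ near $\sigma$. Multiplication by $2$ is \'etale on $G$, and the fibres of $G$ over $\sigma$ are additive groups, which have no torsion. Hence $(2s)^*O=s^*O$ near $\sigma$. By (H2), the support of $\Hc_Z(2s)-\Hc_Z(s)$ is disjoint from $\sigma$. Therefore $3\eta_Z(s)\cdot\sigma=0$.

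Suppose that $\sigma$ is multiplicative. We may assume that $\theta_\sigma\in\Z$, and then choose $z$ at each point of $\sigma$ so that $\theta_\sigma=0$. This determines $z$ up to inversion. The local functions $\Theta$ therefore glue to a meromorphic function near $\sigma$, whose divisor has degree $0$ on $\sigma$. By~\eqref{e:tate},
\[
\eta_Z(s)\cdot\sigma=\sum_{Q\in\sigma}\ \sum_{C\neq\sigma}m_C\,(C\cdot\sigma)_Q\,(\theta_C-\theta_\sigma)^2.
\]
Summing over the multiplicative strands gives $\sum_cI_c\varepsilon_cv_c^2$, which proves~\eqref{e:II}.

For~\eqref{e:III}, we start from~\eqref{e:classes} and use that additive strands meet no others:
\begin{align*}
Nn(n-2)-\sum_Pn_P(n_P-2)&=\Bigl(\sum_in_i\sigma_i\Bigr)^2-2\sum_in_i\sigma_i^2\\
&=\sum_{\sigma\neq\sigma'}\sigma\cdot\sigma'-\sum_\sigma\sigma^2.
\end{align*}
In the last line, the sums are over ordered pairs of multiplicative strands and over multiplicative strands. The $j$--invariant has no zeros near a multiplicative strand $\sigma$, and its divisor has degree $0$ on $\sigma$. So $-\sigma^2=\sum_{C\ne\sigma}(m_C/m_\sigma)\,C\cdot\sigma$. A crossing of two strands thus contributes $(C\cdot C')_Q(2+m_C/m_{C'}+m_{C'}/m_C)$ to the last line. A crossing of a strand $C$ with a fibre component $C'$ contributes $(C\cdot C')_Q\,m_{C'}/m_C$. In both cases the contribution is $I_c\varepsilon_c^2$.
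\end{proof}

\subsection{Local contributions}

Give $\MW_\R$ the Euclidean structure defined by $h$. Let $A_P$ be the symmetric operator that represents $a_P$, and $|v_c|$ the norm of the linear form $v_c$. For a real parameter $\tau$, we define the \emph{defects}
\begin{align*}
\delta_P&=(\tr A_P)^2+2\tr A_P^2-2\tau n_P\tr A_P+\tau^2n_P(n_P-2),\\
\delta_c&=I_c\bigl(|v_c|^2-\tau\varepsilon_c\bigr)^2.
\end{align*}
By Lemma~\ref{l:rank}, we can list the non-zero eigenvalues of $A_P$, padded with zeros, as $\alpha_1,\dots,\alpha_{n_P-2}$. Expanding the squares shows that
\begin{equation}\label{e:defect}
\delta_P=\Bigl(\sum_i(\alpha_i-\tau)\Bigr)^2+2\sum_i(\alpha_i-\tau)^2\ \ge\ 2\tau^2(n_P-2-\rk A_P).
\end{equation}
In particular, all defects are non-negative.

\begin{prop}\label{p:local}
For each $p\in\Delta$, the defects of the points $P$ and of the crossings $c$ lying over $p$ add up to at least $2\tau^2N\gamma_p$.
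\end{prop}

\begin{proof}
We may assume that $p$ is singular, or that it is a point of tangency. The points of $Z_0$ over $p$ correspond to the points of $B$ over the line through $o$ and $p$, whose ramification indices add up to $N$. Fix one such point $P_1\in Z_0$, with index $e$. It suffices to find total defect at least $2\tau^2e\gamma_p$ over $P_1$. The strands through $P_1$ correspond to the punctures of $\D_p$, and $\D_{P_1}$ is identified with $\D_p$.

\emph{Case 1: $H^0(\D_p,j_*\V)=0$ and $p$ is singular.} The line through $p$ is transverse to all branches of $\Delta$. So the strands through $P_1$ have pairwise contact of order at least $e$, and they all pass through $e$ successive infinitely near points $P_1,\dots,P_e$. Each disc $\D_{P_l}$ contains the same punctures as $\D_p$. By Lemma~\ref{l:rank}, these points are not multiplicative, so they are blown up, and $n_{P_l}-2=\dim H^1(\D_p,j_*\V)$. The restriction map from $\MW_\Q$ factors through $H^1(\Nc_p,\Ic)$, so $\rk A_{P_l}\le\dim H^1(\Nc_p,\Ic)$. By~\eqref{e:defect}, $\delta_{P_l}\ge2\tau^2\gamma_p$ for each $l$.

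\emph{Case 2: $H^0(\D_p,j_*\V)=0$ and $p$ is smooth.} Then $p$ is a simple tangency with an additive component, and $\gamma_p=2$. The two strands through $P_1$ have contact of order $e/2$. Each of their $e/2$ common points is blown up, and has $n_P=4$. It also has $A_P=0$, because $H^1(\Nc_p,\Ic)=0$. The defects add up to $8\tau^2\cdot e/2=2\tau^2e\gamma_p$.

\emph{Case 3: $H^0(\D_p,j_*\V)\neq0$.} Now $p$ and $P_1$ are multiplicative, and $P_1$ is not blown up. Let $\{f_l=0\}$, for $l=1,\dots,b$, be the branches of $\Delta$ at $p$. Let $\mu_l$ be their intersection numbers with the line through $o$ and $p$. By~\eqref{e:disc}, $\dim H^1(\D_p,j_*\V)=\sum\mu_l-1$.

The functions $z=\prod f_l^{u_l}$, with $u_l\in\Z$, define local sections of the Tate curve, whose classes lie in $H^1(\Nc_p,\Ic)$. If such a class vanishes, then a power of $z$ is a power of $q$ times the exponential of a single-valued function. Comparing winding numbers, the vector $(u_l)$ is then proportional to the vector of orders of $q$ along the branches. So $\dim H^1(\Nc_p,\Ic)\ge b-1$, and
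\[
\gamma_p\le\sum_l(\mu_l-1).
\]
The $l$-th branch lifts to $\mu_l$ strands through $P_1$. By the Puiseux expansion, they have pairwise contact of order at least $e/\mu_l$. They all have the same multiplicity $m$ and the same $\theta$, since these are computed on $\PP^2$. So a crossing of two of them has $v_c=0$ and $\varepsilon_c=2/m$, and $\delta_c\ge4\tau^2e/\mu_l$. These crossings give a total of at least
\[
\sum_l\binom{\mu_l}{2}\frac{4\tau^2e}{\mu_l}=2\tau^2e\sum_l(\mu_l-1)\ge2\tau^2e\gamma_p.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{t:sections}}

\begin{proof}[Proof of Theorem~\ref{t:sections}]
Average~\eqref{e:I} and~\eqref{e:II} with respect to the standard Gaussian measure on $\MW_\R$. A quadratic form with operator $A$ has mean $\tr A$, and its square has mean $(\tr A)^2+2\tr A^2$. In particular, $h$, $h^2$, $v_c^2$, and $v_c^4$ have means $r$, $r(r+2)$, $|v_c|^2$, and $3|v_c|^4$.

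Multiply the averaged relations~\eqref{e:I}, \eqref{e:II}, and~\eqref{e:III} by $1$, $-2\tau$, and $\tau^2$, and add them. By Proposition~\ref{p:local},
\[
N\bigl(r(r+2)-2\tau rn+\tau^2n(n-2)\bigr)\ge\sum_P\delta_P+\sum_c\delta_c\ge2\tau^2N\Gamma.
\]
For $\tau=(r+2)/n$ this becomes $(r+2)(n^2-2n-2\Gamma)\ge rn^2$, which is the statement.
\end{proof}

\section{Obstructions}\label{s:obstruction}

We now bound $\Gamma$ from below. Let $X$ be a smooth projective resolution of $W$ that is an isomorphism over $U$. Write $\pi\colon X\to\PP^2$ for the projection, $X_U=\pi^{-1}(U)$, and $p_g=h^{3,0}(X)$.

\begin{thm}\label{t:obstruction}
We have $\Gamma\ge2n-6-2b_1+2p_g$. If $h^{2,0}(X)=0$, then $b_1=r$.
\end{thm}

\subsection{Counting along the pencil}

The first step plays the role of the Riemann--Hurwitz formula.

\begin{prop}\label{p:euler}
We have $\Gamma=2n-6-2b_1+b_2$.
\end{prop}

\begin{proof}
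We compute the Euler characteristic of the pull-back of $\Ic$ to $\F_1$ in two ways. On $\PP^2$ it is $b_2-2b_1$, and blowing up $o$ adds $\rk\V=2$.

On a general line of the pencil, the Euler characteristic of $\Ic$ is $4-n$. On a special line it differs from this by the sum of the numbers $\chi(\Nc_p,\Ic)-\chi(\D_p,j_*\V)$, over the points $p\in\Delta$ of that line. The two groups $H^0$ agree, so this number is $\gamma_p$. Integrating over $\PP^1$ gives $b_2-2b_1+2=2(4-n)+\Gamma$.
\end{proof}

\subsection{The cohomology of the threefold}

By the decomposition theorem~\cite{BBD},
\begin{equation}\label{e:decomposition}
R\pi_*\Q_X\cong\Q\oplus\Ic[-1]\oplus\Q[-2]\oplus\mathcal K,
\end{equation}
where $\mathcal K$ is supported on $\Delta$.

\begin{prop}\label{p:hodge}
We have $b_2\ge2p_g$. If $h^{2,0}(X)=0$, then $b_1=r$.
\end{prop}

\begin{proof}
The plane has no odd cohomology, and the cohomology of $\mathcal K$ restricts to zero over $U$. So the restriction map $H^3(X)\to H^3(X_U)$ has rank at most $b_2$. Its kernel is the image of the Gysin map from $H^1$ of a resolution of $X\setminus X_U$~\cite{Deligne}, and so it has Hodge types $(2,1)$ and $(1,2)$. Hence the map is injective on $H^{3,0}\oplus H^{0,3}$, and $b_2\ge2p_g$.

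By~\eqref{e:decomposition}, $H^1(\PP^2,\Ic)$ is a summand of $H^2(X,\Q)$. If $h^{2,0}(X)=0$, each of its elements $\xi$ has a non-zero multiple that is the class of a divisor. This divisor has degree $0$ on the general fibre. On $X_U$ it is thus linearly equivalent to $s-O$ plus a pull-back from $U$, for some $s\in\MW(W)$. Its image in the piece $H^1(U,\V)$ of the Leray filtration is $\pm[s]$. Since $H^1(\PP^2,\Ic)$ injects into $H^1(U,\V)$, the class $\xi$ lies in the image of $\MW_\Q$. So $b_1\le r$, and we already know that $r\le b_1$.
\end{proof}

Theorem~\ref{t:obstruction} follows from Propositions~\ref{p:euler} and~\ref{p:hodge}.

\subsection{The proofs of Theorems~\ref{t:main} and~\ref{t:inequality}}

\begin{proof}[Proof of Theorem~\ref{t:inequality}]
Theorems~\ref{t:sections} and~\ref{t:obstruction} give
\[
(r+2)(3n-6-2b_1+2p_g)\le n^2.
\]
The first inequality follows from $b_1\le n-4$. If $h^{2,0}(X)=0$, we substitute $b_1=r$ and rearrange to obtain~\eqref{e:main}.
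\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The restriction of $W$ to a very general plane has canonical singularities~\cite[Lemma~5.17]{KM}, and the countable group $\MW(W)$ injects into its Mordell--Weil group. So we may assume that $m=2$.

Canonical singularities are du Val in codimension $2$, so $W$ is minimal. They are also rational, so $h^{i,0}(X)=h^i(W,\Oc_W)$. The direct images of $\Oc_W$ on $\PP^2$ are $\Oc$ and $\Oc(-k)$, in degrees $0$ and $1$. Hence
\[
h^{2,0}(X)=0,\qquad p_g=\tfrac12(k-1)(k-2).
\]
If $k\le2$, then $r\le n-4\le20$. Let $k\ge3$, and put $R=r+2$. Then~\eqref{e:main} reads $(n-R)(n-2R)\ge k(k-3)R\ge0$. Since $n-R\ge2$, it follows that $2R\le n\le12k$, and therefore
\begin{equation}\label{e:degree}
(12k-R)(12k-2R)\ge k(k-3)R.
\end{equation}
As $R\le6k$, the left-hand side is at most $144k^2-24kR$. This gives $R\le144k/(k+21)<144$, so $r\le141$.
\end{proof}

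For small degrees, \eqref{e:degree} and $R\le6k$ give the following bounds.
\[
\begin{array}{l|ccccc}
k&3&4&5&6&10\\
\hline
\text{restriction to a line}&28&38&48&58&98\\
\text{inequality~\eqref{e:degree}}&16&20&24&27&39
\end{array}
\]

\section{Calabi--Yau threefolds}\label{s:CY}

By a \emph{Calabi--Yau threefold} we mean a projective threefold $Y$ with $\Q$--factorial terminal singularities, $K_Y\sim0$, and $h^1(\Oc_Y)=0$. Its resolutions have $p_g=1$ and $h^{2,0}=0$. We use the following consequence of the work of Grassi~\cite{Grassi} and Gross~\cite[Section~2]{Gross}. An elliptic fibration on $Y$ with a rational section is birational to a minimal Weierstrass model $W$ over a surface $S$, with $f\in H^0(4L)$, $g\in H^0(6L)$, and $L\equiv-K_S$, where $S$ is $\PP^2$, a Hirzebruch surface, or an Enriques surface. We call such a model \emph{anticanonical}.

\begin{prop}\label{p:ruled}
If $S=\F_e$, then $r\le17$. If moreover $e\ge3$, then $r\le16$.
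\end{prop}

\begin{proof}
Since $L$ has degree $2$ on the fibres of the ruling, $W\to\PP^1$ is birational to a family of elliptic K3 surfaces. The group $\MW(W)$ injects into the Mordell--Weil group of a very general member $Y_t$, which has Picard number at most $20$. By the Shioda--Tate formula, $r\le18-\sum_v(\kappa_v-1)$, where the $\kappa_v$ are the numbers of components of the singular fibres of $Y_t$.

If $e\ge3$, then $L$ has degree $2-e$ on the section of square $-e$. So $f$ and $g$ vanish along it to orders at least $4(e-2)/e$ and $6(e-2)/e$, and hence at least $2$. The corresponding fibre of $Y_t$ has at least three components, so $r\le16$.

It remains to exclude $r=18$. In that case $Y_t$ has Picard number $20$ and no reducible fibres. The space $\NS(Y_t)_\Q$ is spanned by the fibre and by elements of $\MW(W)$, so the monodromy of the family acts trivially on $\NS(Y_t)$. It therefore acts trivially on $T^*/T$, where $T$ is the transcendental lattice. This lattice is positive definite of rank $2$, and the monodromy acts on it by rotations. These cannot all be trivial: otherwise the global invariant cycle theorem~\cite{Deligne} would give a non-zero holomorphic $2$--form on a resolution of $Y$. For a non-trivial rotation $\rho$ we have $(\rho-1)T^*\subset T$, so
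\[
|T^*/T|\le\det(\rho-1)\le4.
\]

Let $M$ be the orthogonal complement of the fibre and of the zero section in $\NS(Y_t)$, with the sign of the form reversed. It is even and positive definite, of rank $18$ and determinant $|T^*/T|\le4$. It has no vectors of square $2$, as there are no reducible fibres. The unit balls centred at the points of $M$ thus form a packing of $\R^{18}$, of density at least $\frac12\cdot\pi^9/9!>0.04$. By Blichfeldt's theorem~\cite{Blichfeldt}, a packing of $\R^d$ has density at most $(d/2+1)2^{-d/2}$, which is less than $0.02$ for $d=18$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:CY}]
If $S$ is an Enriques surface, then the discriminant is empty. The fibration becomes a product over the K3 cover, and every map from a K3 surface to an elliptic curve is constant. Sections therefore correspond to points of the fibre that are fixed by the monodromy. The monodromy is $-1$, since otherwise $h^1(\Oc_Y)\neq0$. So $r=0$.

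If $S=\F_1$, contracting the $(-1)$--curve gives an anticanonical model over $\PP^2$. If $S=\PP^2$, then $k=3$ and $n\le36$. Since $p_g=1$, $h^{2,0}=0$, and $n-r-2>0$, inequality~\eqref{e:main} gives $2r+4\le n$. So $r\le16$.

The other bases are covered by Proposition~\ref{p:ruled}.
\end{proof}

\begin{rmk}
Anticanonical Weierstrass models over $\PP^m$ have degree $m+1$, so restriction to a line gives the bound $10m+8$. If their singularities are canonical, then~\eqref{e:degree} lowers this from $38$ to $20$ for fourfolds over $\PP^3$, and Theorem~\ref{t:main} gives a bound that does not depend on the dimension.
\end{rmk}

\end{document}
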